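\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dep}{dep}

\begin{document}

\title{An Ostrowski theorem for multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M32; Secondary 11S80, 05E05}

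\begin{abstract}
We classify, over every complete valued field, the solutions of the double shuffle relations of Kaneko--Zagier and Hirose that satisfy one bound on their size. Up to scaling, the non-trivial solutions are the multiple harmonic sums modulo a prime $p$, the refined symmetric multiple zeta values, and the complex conjugates of the latter. Thus there is one solution for each place of $\QQ$, and these solutions are the two sides of the Kaneko--Zagier conjecture. The same method characterizes the $p$-adic multiple zeta values by a strong form of integrality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Real and $p$-adic multiple zeta values}
An \emph{index} is a tuple $\fs=(s_1,\dots,s_r)$ of positive integers, of depth $\dep(\fs):=r$ and weight $\wt(\fs):=s_1+\cdots+s_r$. We put
$$\zeta_{<N}(\fs):=\sum_{0<n_1<\cdots<n_r<N}\frac{1}{n_1^{s_1}\cdots n_r^{s_r}}.$$
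For $s_r\geq2$, the limit as $N\to\infty$ is the multiple zeta value (MZV) $\zeta(\fs)$. Ihara, Kaneko and Zagier \cite{IKZ06} conjectured that the regularized double shuffle relations imply all relations among MZVs. Furusho's $p$-adic MZVs \cite{F04} satisfy these relations too \cite{FJ07}, and they are bounded.

\begin{theorem}[\cite{AHY,Cha17}]\label{AHY}
All $p$-adic MZVs lie in $\ZZ_p$.
\end{theorem}

Y.-T.~Chen \cite{Che20} proved a function field analogue for almost all places, and used it to assemble the MZVs at all places into adelic MZVs. This point of view suggests a converse problem. \emph{Do the double shuffle relations and a local bound determine the MZVs at each place?}

Relations of geometric origin cannot do this alone. The associator relations are now known to be exactly the motivic ones \cite{OAI26,H26}, and they still have a free parameter in every odd weight $\geq3$.

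\subsection{Finite and symmetric multiple zeta values}
The problem has a uniform answer in the setting of Kaneko and Zagier (see \cite{K19}). Their \emph{finite MZVs} are
$$\zeta_{\mathcal A}(\fs):=(\zeta_{<p}(\fs)\bmod p)_p\in\mathcal A:=\Big(\prod_p\mathbb F_p\Big)\otimes\QQ.$$
The Kaneko--Zagier conjecture says that these satisfy exactly the same relations as the \emph{symmetric MZVs}, which are real numbers taken modulo $\pi^2$. Hirose \cite{H20} lifted the symmetric MZVs to the \emph{refined symmetric MZVs}
$$\zeta_{RS}(\fs):=\frac{-1}{2\pi i}\int_\gamma w_\fs,\qquad w_\fs:=e_1e_0^{s_1-1}e_1\cdots e_0^{s_r-1}e_1.$$
This is an iterated integral of $e_0=dz/z$ and $e_1=dz/(1-z)$ along a loop $\gamma$ from $0$ that turns once counterclockwise around $1$. Up to conjugation, the same numbers were obtained in \cite{BTT18} as limits of harmonic sums at roots of unity.

Both families obey the stuffle product. Both satisfy a shuffle relation with a parameter $\mu$, which is $0$ for the finite MZVs \cite{K19,J14} and $-2\pi i$ for $\zeta_{RS}$ \cite{H20}. We recall these relations in Section~\ref{S:rel}, and call their solutions \emph{symmetric solutions}.

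The bound that we impose is the following. Let $s_{(1)}\geq\cdots\geq s_{(r)}$ be the entries of $\fs$ in decreasing order, and put
$$\Pi(\fs):=1^{s_{(1)}}2^{s_{(2)}}\cdots r^{s_{(r)}}.$$
A function $Z$ from indices to a valued field is \emph{of exponential type} if there is $C>0$ such that
\begin{equation}\label{E:type}
|Z(\fs)|\leq C^{\wt(\fs)}/\Pi(\fs)\quad\mbox{for all }\fs.
\end{equation}
Over a $p$-adic field this is a lower bound for valuations that grows faster than linearly in the depth.

\subsection{Outline and main result}
In Section~2, we recall the double shuffle relations and check \eqref{E:type} for the known solutions.

In Section~3, we use only the stuffle product. We prove a factorization theorem of Weierstrass type for its characters of exponential type.

In Section~4, we bring in the shuffle relations and prove our main result.

\begin{theorem}\label{main}
Let $K$ be $\CC$ or a complete non-archimedean field, possibly trivially valued. The non-trivial symmetric solutions of exponential type with values in $K$ are exactly the following, where $c\in K^\times$.
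\begin{enumerate}
\item If $K$ has characteristic $p>0$: $\ Z(\fs)=c^{\wt(\fs)}\zeta_{<p}(\fs)$.
\item If $K=\CC$: $\ Z(\fs)=c^{\wt(\fs)}\zeta_{RS}(\fs)$ and $Z(\fs)=c^{\wt(\fs)}\overline{\zeta_{RS}(\fs)}$.
\end{enumerate}
There are none if $K$ is non-archimedean of characteristic $0$.
\end{theorem}

So, up to scaling, conjugation and extension of the field, these solutions correspond bijectively to the places of $\QQ$. The two families compared by Kaneko and Zagier are all the solutions of a single problem, whose statement mentions neither primes nor $\pi$.

In Section~5, we apply the classification to $p$-adic MZVs and finite MZVs. Theorem~\ref{padic} shows that \eqref{E:type} singles out the Frobenius elements among the convergent $p$-adic solutions of the regularized double shuffle relations. Corollary~\ref{null} describes all relations among finite MZVs in terms of double shuffle relations and depth.

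The model for these results is Wielandt's characterization of the gamma function by its functional equation and a bound. The closest earlier result that we know to Section~3 is Gnedin's description \cite{Gn97} of the non-negative real characters of quasi-symmetric functions by ordered alphabets. We assume no positivity. We do not prove the conjectures of Ihara--Kaneko--Zagier or Kaneko--Zagier, and our theorems say nothing about solutions that violate \eqref{E:type}.

\section{Preliminaries}
\subsection{Notations}
\begin{itemize}
\item $\NN$ is the set of positive integers, and $\{1\}^r:=(1,\dots,1)$ has depth $r$.
\item $K$ is $\CC$ with its usual absolute value, or a complete non-archimedean field. In Sections~3 and~4 we enlarge $K$ so that it is algebraically closed and non-trivially valued.
\item $\|f\|_R:=\sum_{\mathbf l}|f_{\mathbf l}|R^{|\mathbf l|}$ for a power series $f=\sum_{\mathbf l}f_{\mathbf l}u^{\mathbf l}$ in several variables.
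\item The \emph{residue} of $f$ at $X=n$ means the value of $(n-X)f$ at $X=n$.
\end{itemize}

\subsection{Basic setting}
Let $\cQ$ be the ring of quasi-symmetric functions. It has the $\ZZ$-basis
$$M_\fs:=\sum_{i_1<\cdots<i_r}x_{i_1}^{s_1}\cdots x_{i_r}^{s_r},\qquad M_\varnothing:=1,$$
and its product is the stuffle product. A \emph{character} is a ring homomorphism $Z:\cQ\to K$, and we write $Z(\fs):=Z(M_\fs)$. It is \emph{trivial} if it vanishes on all non-empty indices. It is \emph{of type} $(c,C)$, where $c\geq1$, if $|Z(\fs)|\leq c\,C^{\wt(\fs)}/\Pi(\fs)$ for all $\fs$. This implies \eqref{E:type} with $cC$ in place of $C$.

We attach to $Z$ the series
$$F_Z(X_1,\dots,X_r):=\sum_{\fs\in\NN^r}Z(\fs)\prod_{j=1}^rX_j^{s_j-1},\qquad E_Z(u):=\sum_{r\geq0}Z(\{1\}^r)(-u)^r.$$
Since $E_Z(u)=Z(\prod_i(1-ux_i))$, we have $F_Z(X)=-E_Z'(X)/E_Z(X)$. Under \eqref{E:type}, $E_Z$ is an entire function of exponential type.

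Concatenation of alphabets gives an associative product of characters,
$$(Z\cdot Z')(\fs):=\sum_{i=0}^rZ(s_1,\dots,s_i)Z'(s_{i+1},\dots,s_r),$$
and $E_{Z\cdot Z'}=E_ZE_{Z'}$. For $n\in K^\times$, let $[n]$ be evaluation at the one-letter alphabet $x_1=1/n$. Thus $E_{[n]}=1-u/n$ and $\zeta_{<N}=[1]\cdots[N-1]$.

\subsection{The double shuffle relations}\label{S:rel}
Let $t\in K$. If $t\neq0$, assume that $K$ is non-archimedean and that all the series $F_Z$ converge for $|X_j|\leq|t|$. The \emph{$t$-shuffle relation} says that for every $r\geq1$,
\begin{equation}\label{E:t}
\sum_{l=0}^{r}F_Z(X_1,\dots,X_l,\,X_l+Y,\dots,X_{r-1}+Y)=0,
\end{equation}
where $X_0:=0$ and $X_r:=t-Y$. For $t=0$, this is the shuffle relation of Kaneko and Zagier with one factor of depth one. For general $t$, see \cite{OSY21}.

Now let $\mu\in K^\times$, and put $Z(w_\fs):=Z(\fs)$, with $w_\varnothing=e_1$. \emph{Hirose's shuffle relation} is
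\begin{equation}\label{E:mu}
Z(w_\fs\sh w_{\fs'})=\mu\,Z(\fs)Z(\fs').
\end{equation}
By \cite{H20}, $\zeta_{RS}$ is a character satisfying \eqref{E:mu} with $\mu=-2\pi i$.

\begin{definition}
A \emph{symmetric solution} with parameter $\mu\in K$ is a character that satisfies \eqref{E:mu} if $\mu\neq0$, and \eqref{E:t} with $t=0$ if $\mu=0$.
\end{definition}

Every symmetric solution satisfies
\begin{equation}\label{E:ones}
(r+1)!\,Z(\{1\}^r)=\mu^r\qquad(r\geq1).
\end{equation}
To see this, take shuffle powers of $e_1$ in \eqref{E:mu}, or constant terms in \eqref{E:t}. The only other case of \eqref{E:mu} that we need has $\fs$ and $\fs'$ of depth one. With $F=F_Z$, it reads
\begin{equation}\label{E:11}
\mu F(X)F(Y)=F(X,0,Y)+F(Y,0,X)+\sum_{U,V\in\{X,Y\}}F(U,X+Y,V).
\end{equation}
Multiplying $Z(\fs)$ by $c^{\wt(\fs)}$ replaces $\mu$ by $c\mu$ and $t$ by $t/c$.

For $a\in\NN\cup\{\infty\}$, we define
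$$h_{p,a}(\fs):=\sum_{\substack{0<n_1<\cdots<n_r<1\\ n_j\in p^{-a}\ZZ}}\frac1{n_1^{s_1}\cdots n_r^{s_r}}\in\ZZ_p,$$
where $p^{-\infty}\ZZ:=\ZZ[1/p]$. For finite $a$ this is $p^{a\wt(\fs)}\zeta_{<p^a}(\fs)$, and $h_{p,\infty}$ is the limit as $a\to\infty$.

\begin{proposition}\label{exist}
The following assertions hold.
\begin{enumerate}
\item The characters $\zeta_{<p}\bmod p$ and $h_{p,a}$ are of exponential type. They satisfy \eqref{E:t} with $t=0$ and $t=1$ respectively.
\item The character $\zeta_{RS}$ is of exponential type.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may take $C=p$ for $\zeta_{<p}\bmod p$. We may take $C=1$ for $h_{p,a}$, since the $j$-th largest value of $|1/n|$ in its alphabet is at most $1/j$. Also $|h_{p,a}(\fs)|\leq p^{-\wt(\fs)}$, so its series converge on the unit polydisc.

It remains to check \eqref{E:t} for $\zeta_{<N}$ and $t=N$, as an identity of rational functions. By induction on $r$,
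$$\sum_{l=0}^r\frac1{\sigma_1\cdots\sigma_l(\sigma_l+\tau)\cdots(\sigma_{r-1}+\tau)}=\frac{\sigma_r+\tau}{\tau\sigma_1\cdots\sigma_r}\qquad(\sigma_0:=0).$$
Put $\sigma_j=n_j-X_j$ and $\tau=N-n_r-Y$, so that $\sigma_r+\tau=0$. Summing over $0<n_1<\cdots<n_r<N$ gives \eqref{E:t}.

(2) Parametrize $\gamma$ by $z=e^{u(\tau)}$, $\tau\in\mathbb R$. Here $u$ moves at unit speed from $-\infty$ to $-1$, around the unit circle, and back. Then $|e_0|=d\tau$ and $|e_1|\leq Ae^{-|\tau|}d\tau$ for a constant $A$. With $\delta_j:=\tau_j-\tau_{j-1}$, we get
$$2\pi|\zeta_{RS}(\fs)|\leq A^{r+1}\int_{\tau_0<\cdots<\tau_r}e^{-\sum|\tau_j|}\prod_{j=1}^r\frac{\delta_j^{s_j-1}}{(s_j-1)!}\,d\tau_0\cdots d\tau_r.$$
Pairing $\tau_i$ with $\tau_{r-i}$ shows that $\sum|\tau_j|\geq\sum b_j\delta_j$, where $b_j:=\min(j,r+1-j)$. Hence $\sum|\tau_j|\geq\frac12|\tau_0|+\frac12\sum b_j\delta_j$, and the integral is at most $4\prod(2/b_j)^{s_j}$. The $j$-th smallest of the $b_i$ is at least $j/2$, so this is at most $4^{\wt(\fs)+1}/\Pi(\fs)$.
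\end{proof}

\section{Characters of exponential type}
The aim of this section is to factor a character $Z$ according to the zeros of $E_Z$.

\subsection{Meromorphic continuation}
For an index $\fs$ and a non-empty set $J$ of its positions, put
$$G_{\fs,J}(u):=\sum_{\mathbf l\in\ZZ_{\geq0}^J}Z(\fs+\mathbf l)\,u^{\mathbf l},\qquad u=(u_j)_{j\in J}.$$
The series $F_Z$ are the cases where $\fs=\{1\}^r$ and $J$ contains all positions.

\begin{lemma}\label{mero}
Let $Z$ be of type $(c,C)$, and let $h:=|J|$.
\begin{enumerate}
\item The series $G_{\fs,J}(u)\prod_{j\in J}E_Z(u_j)$ is entire. For every $R>0$,
$$\Big\|G_{\fs,J}(u)\prod_{j\in J}E_Z(u_j)\Big\|_R\leq2c\,(4h)^{h(5CR+1)}\frac{(15C)^{\wt(\fs)}}{\Pi(\fs)}.$$
\item If $h=2$, the one-variable series $G_{\fs,J}(u,u)E_Z(u)$ is entire.
\end{enumerate}
\end{lemma}

\begin{proof}
The series in (1) is obtained by applying $Z$ coefficientwise to
$$\sum_{i_1<\cdots<i_r}x_{i_1}^{s_1}\cdots x_{i_r}^{s_r}\prod_{j\in J}\prod_{i\neq i_j}(1-u_jx_i).$$
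Replace its coefficients by their ordinary absolute values, and each $u_j$ by $R$. The result $\sum_\fm b_\fm M_\fm$ is dominated coefficientwise by $M_\fs\prod_i(1+Rx_i)^h$.

Fix $\fm$, of depth $m$. Evaluate at the arrangement of $(5C/1,\dots,5C/m)$ for which $M_\fm=(5C)^{\wt(\fm)}/\Pi(\fm)$. We obtain
$$b_\fm\frac{(5C)^{\wt(\fm)}}{\Pi(\fm)}\leq\binom mr\frac{(5C)^{\wt(\fs)}}{\Pi(\fs)}\binom{m+5CR}{m}^h.$$
We have $\binom mr\leq3^r(4/3)^m\leq3^r2^{m/2}$. We also have $\binom{m+A}{m}\leq z^{-m}(1-z)^{-A-1}$ for $A\geq0$ and $0<z<1$. Take $z=2^{-1/(2h)}$, so that $1-z\geq1/(4h)$. Then
$$b_\fm|Z(\fm)|\leq c\,\frac{2^{\dep(\fm)}}{5^{\wt(\fm)}}\,(4h)^{h(5CR+1)}\frac{(15C)^{\wt(\fs)}}{\Pi(\fs)}.$$
Since $\sum_\fm2^{\dep(\fm)}5^{-\wt(\fm)}=2$, assertion (1) follows.

For (2), let $J=\{j,j'\}$. The double product above is replaced by $\prod_{i\neq i_j,i_{j'}}(1-ux_i)$, and the same estimate applies with $h=1$.
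\end{proof}

\subsection{Characters without small zeros}
Next we show that $Z$ is small when $E_Z$ has no zeros in a large disc.

\begin{proposition}\label{small}
Let $Z$ be of type $(c,C)$ and let $R\geq\max(2,1/C)$. Suppose that the coefficient of $u^l$ in $1/E_Z(u)$ has absolute value at most $cR^{-l}$ for all $l$. Let $\fs$ have weight $w$ and depth $r\geq1$.
\begin{enumerate}
\item If $K$ is non-archimedean, then $|Z(\fs)|\leq(41/R)^w$.
\item If $K=\CC$ and $c\leq e^{BR}$, then $|Z(\fs)|\leq A\,R^{r-w}(\log R)^r$, where $A$ depends only on $\fs$, $B$ and $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $h:=\lceil CR\rceil$. Let $\rho_j:=1/R$ for $j\leq h$ and $\rho_j:=C/j$ for $j>h$, and write $\rho^\fm:=\prod_j\rho_j^{m_{(j)}}$. We first claim that for every index $\fm$,
\begin{equation}\label{E:crude}
|Z(\fm)|\leq c'\,41^{\wt(\fm)}\rho^\fm,\qquad c':=2e^hc^{h+1}(4h)^{h(5h+1)}.
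\end{equation}
Suppose that $\fm=\fn+\mathbf l$, where $\mathbf l\geq0$ is supported on a set $J$ of at most $h$ positions. Dividing the series of Lemma~\ref{mero}(1) by $\prod_{j\in J}E_Z(u_j)$ gives
$$|Z(\fm)|\leq e^{-h}c'\,15^{\wt(\fn)}\frac{C^{\wt(\fn)}}{\Pi(\fn)}R^{-|\mathbf l|}.$$
If $\dep(\fm)\geq h$, obtain $\fn$ by lowering the $h$ largest entries of $\fm$ to $m_{(h)}$, and use $C^h/h!\leq(e/R)^h$. If $\dep(\fm)=m<h$, take $\fn=\{1\}^m$ and use $C^m/m!\leq e^hR^{-m}$. As $15e<41$, both cases give \eqref{E:crude}.

We now remove $c'$ by taking powers. Write $M_\fs^n=\sum_\fm a_\fm M_\fm$ with integers $a_\fm\geq0$. Only indices of weight $nw$ and depth at most $nr$ occur. In the non-archimedean case, \eqref{E:crude} gives $|Z(\fs)|^n\leq c'(41/R)^{nw}$, and (1) follows as $n\to\infty$.

Let $K=\CC$. Evaluating $M_\fs^n$ at a suitable arrangement of $\rho_1,\dots,\rho_{\dep(\fm)}$ gives
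$$a_\fm\rho^\fm\leq\prod_{i=1}^r\Big(\sum_{j\leq nr}\rho_j^{s_i}\Big)^n\leq\Big(R^{r-w}\big(2C+C\log(nr)\big)^r\Big)^n.$$
There are fewer than $2^{nw}$ indices of weight $nw$. Hence
$$|Z(\fs)|\leq(c')^{1/n}\,82^wR^{r-w}\big(2C+C\log(nr)\big)^r.$$
Take $n=\lceil\log c'\rceil$. Then $n=O(R^3)$, and (2) follows.
\end{proof}

For $b\in\CC$, put $\mathbf e_b(\{1\}^r):=b^r/r!$, and $\mathbf e_b(\fs):=0$ for all other indices.

\begin{corollary}\label{nozero}
Let $Z$ be a complex character of exponential type such that $E_Z$ has no zeros. Then $Z=\mathbf e_b$ with $b=Z(1)$.
\end{corollary}

\begin{proof}
By Hadamard's theorem, $E_Z=e^{-bu}$. Let $R\to\infty$ in Proposition~\ref{small}(2).
\end{proof}

\subsection{Factorization}
Put $\cQ^\bullet:=\cQ\otimes\ZZ[z]\otimes\cQ$. For $f=q\otimes z^k\otimes q'$, let
$$f_i:=q(x_1,\dots,x_{i-1})\,x_i^k\,q'(x_{i+1},x_{i+2},\dots),$$
and extend linearly. So $\cQ^\bullet$ consists of functions of an alphabet with one marked letter. Let $\Delta:\cQ\to\cQ^\bullet$ be the homomorphism with $(\Delta q)_i=q$ for all $i$. To give a factorization $Z=Z'\cdot[n]\cdot Z''$ into characters is to give a ring homomorphism $W$ on $\cQ^\bullet$ such that
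\begin{equation}\label{E:W}
W\circ\Delta=Z,\qquad W(z)=1/n.
\end{equation}

\begin{proposition}\label{split}
Let $Z$ be of exponential type, and let $n$ be a zero of $E_Z$.
\begin{enumerate}
\item If $n$ is a simple zero, there are unique characters $Z',Z''$ of exponential type with $Z=Z'\cdot[n]\cdot Z''$. The residue of $F_Z(X_1,\dots,X_r)$ at $X_i=n$ is $$F_{Z'}(X_1,\dots,X_{i-1})F_{Z''}(X_{i+1},\dots,X_r).$$
\item Let $K$ be non-archimedean and $Z$ of type $(1,C)$. For $n$ of any multiplicity, $Z=Z'\cdot[n]\cdot Z''$ with $Z',Z''$ of type $(1,C)$ over a complete extension of $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $f\in\cQ^\bullet$, put
$$T_u(f):=Z\Big(\sum_i\frac{f_i\,x_i}{1-ux_i}\Big).$$
By Lemma~\ref{mero}(1), this is meromorphic in $u$ with at most a simple pole at $n$. Let $W(f)$ be its residue there. We have
$$T_u(1)=-E_Z'/E_Z,\qquad T_u(\Delta q)=Z(q)T_u(1),\qquad T_u(1)-uT_u(z)=Z(M_{(1)}).$$
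Hence $W(1)=1$ and \eqref{E:W} holds. Moreover,
$$T_u(f)T_u(g)=\frac{d}{du}T_u(fg)+Z\Big(\sum_{i\neq j}\frac{f_ig_j\,x_ix_j}{(1-ux_i)(1-ux_j)}\Big).$$
The last term is a finite combination of series $G_{\fs,J}(u,u)$. By Lemma~\ref{mero}(2), it has at most a simple pole at $n$. Comparing double poles gives $W(f)W(g)=W(fg)$.

The values $Z'(\fs)$ and $Z''(\fs)$ are residues of the series $G$ for the indices $(\fs,1)$ and $(1,\fs)$. So $Z'$ and $Z''$ are of exponential type by Lemma~\ref{mero}(1). In any such factorization $E_{Z'}(n)E_{Z''}(n)\neq0$, so $F_{Z'}$ and $F_{Z''}$ have no pole along $X_i=n$. This gives the residue formula, and the formula gives uniqueness.

(2) Call $(x_1,\dots,x_m)\in K^m$ \emph{admissible} if the $j$-th largest $|x_i|$ is at most $C/j$ for every $j$. Let $\cB$ and $\cB^\bullet$ be the completions of $\cQ\otimes K$ and $\cQ^\bullet\otimes K$ for the supremum norm over all admissible points and all markings. The norm of $\sum q_\fs M_\fs$ is $\max|q_\fs|C^{\wt(\fs)}/\Pi(\fs)$, so $Z$ extends continuously to $\cB$.

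We claim that $1-nz$ and $\Delta(\ker Z)$ generate a proper ideal of $\cB^\bullet$. For $g\in\cB^\bullet$, define
$$\mathrm N(1+zg):=\prod_i(1+x_ig_i)=\sum_{j\geq0}\sigma_j(g),$$
where $\sigma_j(g)\in\cB$ is the $j$-th elementary symmetric function of the $x_ig_i$. Since $\|\sigma_j(g)\|\leq(C\|g\|)^j/j!$, the sum converges in $\cB$. The map $\mathrm N$ is multiplicative.

Suppose that $1=(1-nz)f+g$, where $g$ is a finite sum $\sum_l\Delta(q_l)g^{(l)}$ with $q_l\in\ker Z$. Then $(1-nz)(1+nzf)=1-nzg$. For $j\geq1$, the element $\sigma_j(g)$ is a homogeneous polynomial of degree $j$ in the $q_l$ with coefficients in $\cB$. So $Z$ kills it, and applying $Z\circ\mathrm N$ gives
$$E_Z(n)\cdot Z(\mathrm N(1+nzf))=1.$$
This is absurd, and the claim follows.

The closure of a proper ideal is proper. A non-zero commutative Banach ring has a bounded homomorphism to a complete valued field \cite[Thm.~1.2.1]{Ber90}. We thus obtain $W$ satisfying \eqref{E:W} and $|W(f)|\leq\|f\|$, which proves (2).
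\end{proof}

\begin{theorem}\label{alphabet}
Let $K$ be non-archimedean and let $Z$ be of exponential type. Let $(n_a)_{a\in\Lambda}$ be the zeros of $E_Z$, listed with multiplicity. There is a total order on $\Lambda$ such that for all $\fs$,
$$Z(\fs)=\sum_{a_1<\cdots<a_r}\frac1{n_{a_1}^{s_1}\cdots n_{a_r}^{s_r}}.$$
\end{theorem}

\begin{proof}
Let $Z$ be of type $(1,C)$, so that all $|n_a|\geq1/C$. The set $\Lambda_R:=\{a:|n_a|\leq R\}$ is finite. Repeated use of Proposition~\ref{split}(2) gives an ordering $n_1,\dots,n_m$ of these zeros and a factorization
$$Z=Z_0\cdot[n_1]\cdot Z_1\cdots[n_m]\cdot Z_m,$$
with every $Z_j$ of type $(1,C)$. As $E_{Z_j}$ has no zeros in $|u|\leq R$, the coefficient of $u^l$ in $1/E_{Z_j}$ has absolute value at most $R^{-l}$. By Proposition~\ref{small}(1), for large $R$,
$$\big|Z(\fs)-([n_1]\cdots[n_m])(\fs)\big|\leq41\,C^{\wt(\fs)-1}/R.$$
Let $R\to\infty$ along a sequence for which the orderings stabilize on every finite subset of $\Lambda$.
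\end{proof}

\section{Solutions of the double shuffle relations}
\subsection{The finite places}
We treat all values of $t$ together.

\begin{theorem}\label{finite}
Let $K$ be non-archimedean. Let $Z$ be a non-trivial character of exponential type satisfying the $t$-shuffle relation. Then one of the following holds.
\begin{enumerate}
\item $K$ has characteristic $p$, $t=0$, and $Z(\fs)=c^{\wt(\fs)}\zeta_{<p}(\fs)$ for some $c\in K^\times$.
\item $K$ has characteristic $0$ and residue characteristic $p$, $t\neq0$, and $Z(\fs)=t^{-\wt(\fs)}h_{p,a}(\fs)$ for some $a\in\NN\cup\{\infty\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{alphabet}, $\Lambda$ is non-empty and
$$F_Z(X_1,\dots,X_r)=\sum_{a_1<\cdots<a_r}\prod_{j=1}^r\frac1{n_{a_j}-X_j}.$$
Relation \eqref{E:t} continues to an identity of meromorphic functions. For $\nu\in K^r$, let $\kappa(\nu)\in K$ be the image of the number of chains $a_1<\cdots<a_r$ with $n_{a_j}=\nu_j$ for all $j$. Put $\nu_0:=0$ and $\nu_{r+1}:=t$.

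Fix $1\leq i\leq r$, and take $Y$ such that no $\nu_j\pm Y$ is a zero of $E_Z$. In \eqref{E:t}, take residues at $X_j=\nu_j$ for $1\leq j<i$, and at $X_j=\nu_{j+1}-Y$ for $i\leq j<r$. Only the terms $l=i-1$ and $l=i$ have all these poles. They give
$$\sum_{\beta\in K}\kappa(\nu_1,\dots,\nu_{i-1},\beta,\nu_{i+1},\dots,\nu_r)\Big(\frac1{\beta-\nu_{i-1}-Y}+\frac1{\beta-\nu_{i+1}+Y}\Big)=0.$$
Now take the residue at $Y=\nu_i-\nu_{i-1}$. It shows that $\kappa(\nu)$ is unchanged when $\nu_i$ is replaced by $\nu_{i-1}+\nu_{i+1}-\nu_i$.

Choose $R\geq|t|$ with $\Lambda_R\neq\emptyset$, and let $\nu=(\nu_1,\dots,\nu_{N-1})$ list the zeros indexed by $\Lambda_R$ in their order. Then $\kappa(\nu)=1$. After the replacement above, all entries still have absolute value at most $R$. But $\nu$ is the only such sequence of length $N-1$ with $\kappa\neq0$. Therefore $\nu_i-\nu_{i-1}=\nu_{i+1}-\nu_i$ for all $i$, that is,
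$$\nu_j=jd\quad(0<j<N),\qquad t=Nd$$
for some $d\neq0$.

Since $\nu_j-\nu_i=\nu_{j-i}\neq0$ for $i<j$, these zeros are simple, and so they are poles of $F_Z(X)$. Convergence on $|X|\leq|t|$ forces $|\nu_j|>|t|$. Hence $|N|<|j|$ in $K$ for all $0<j<N$.

In characteristic $p$ this means $N=p$, whatever $R$ is, and we get (1) with $c=1/d$. In characteristic $0$ it means that the residue characteristic is a prime $p$ and that $N$ is a power of $p$. Then $\Lambda_R$ gives the set $t\cdot(N^{-1}\ZZ\cap(0,1))$ in its natural order. Letting $R\to\infty$, we get (2).
\end{proof}

\subsection{The infinite place}
Here the zeros of $E_Z$ are known from \eqref{E:ones}. We have to find their order and the factors between them.

\begin{theorem}\label{infinite}
Let $Z$ be a complex symmetric solution of exponential type with $\mu\neq0$. After a scaling, $\mu=\pm2\pi i$ and
\begin{equation}\label{E:limit}
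Z=\lim_{N\to\infty}[1]\cdots[N]\cdot\mathbf e_{\mu/2}\cdot[-N]\cdots[-1].
\end{equation}
\end{theorem}

\begin{proof}
Scale so that $\mu=2\pi i$, and write $F:=F_Z$. By \eqref{E:ones},
$$E_Z(u)=\frac{1-e^{-\mu u}}{\mu u},\qquad F(X)=\frac1X-\frac{\mu}{e^{\mu X}-1}.$$
The zeros of $E_Z$ are the non-zero integers, and they are simple.

\emph{Step 1. An order on $\ZZ\setminus\{0\}$.} Proposition~\ref{split}(1) gives $Z=Z_{<n}\cdot[n]\cdot Z_{>n}$ for each $n\neq0$. Write $a\prec b$ if $a$ is a zero of $E_{Z_{<b}}$. In that case, factoring $Z_{<b}$ at $a$ and using uniqueness gives
$$Z=Z_{<a}\cdot[a]\cdot Z_{a,b}\cdot[b]\cdot Z_{>b}$$
for a character $Z_{a,b}$ of exponential type. If instead $a$ is a zero of $E_{Z_{>b}}$, the same argument gives $b\prec a$. Hence $\prec$ is a total order. We write $F_{<n}$, $F_{>n}$ and $F_{a,b}$ for the series of these characters.

\emph{Step 2. Two kinds of zeros.} Put
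$$L_n:=F_{<n}(X)+F_{<n}(n-X),\qquad R_n:=F_{>n}(X)+F_{>n}(n-X).$$
The formula for $F$ gives $L_n+R_n=\mu$. The residue of \eqref{E:11} along $X+Y=n$ gives $L_nR_n=0$. So $L_n=\lambda_n\mu$ for a constant $\lambda_n\in\{0,1\}$. Since $L_n$ has no poles,
\begin{equation}\label{E:sym}
a\prec n\iff n-a\prec n\qquad(a\neq0,n).
\end{equation}
By Hadamard's theorem, $F_{<n}(X)$ is a constant plus $\sum_{a\prec n}(\frac1{a-X}-\frac1a)$. Its imaginary part is therefore constant on the real axis. Away from the poles, we find on that axis
\begin{equation}\label{E:im}
\mathrm{Im}\,F_{<n}=\pi\lambda_n,\quad\mathrm{Im}\,F_{>n}=\pi(1-\lambda_n),\quad\mathrm{Im}\,F_{a,b}=\pi(\lambda_b-\lambda_a).
\end{equation}

\emph{Step 3. Determination of the order.} The residue of \eqref{E:11} at $X=a$ is
\begin{align*}
\mu F(Y)={}&F_{>a}(0,Y)+F_{>a}(a+Y,Y)+F_{>a}(a+Y,a)\\
&+F_{<a}(Y,0)+F_{<a}(Y,a+Y)+F_{<a}(a,a+Y).
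\end{align*}
Let $a\prec b$ and $c:=a+b$. By \eqref{E:sym}, $c$ does not lie between $a$ and $b$. Taking the residue at $Y=b$, we obtain
$$\mu=F_{a,b}(0)+F_{a,b}(c)+\begin{cases}0&\mbox{if }c=0,\\ F_{>c}(a)+F_{>c}(b)&\mbox{if }b\prec c,\\ F_{<c}(a)+F_{<c}(b)&\mbox{if }c\prec a.\end{cases}$$
By \eqref{E:im}, the difference $\lambda_b-\lambda_a$ equals $1$, $\lambda_c$ and $1-\lambda_c$ in the three cases.

Let $P:=\{n:\lambda_n=0\}$. In all cases $\lambda_a\leq\lambda_b$, so $P$ is an initial segment for $\prec$. By the first case, $P$ contains exactly one of $n$ and $-n$. Suppose that $a\prec b$ both lie in $P$. The first case is then impossible. So is the third, which would give $\lambda_c=1$ with $c\prec a$. Hence $a+b\in P$.

Scaling by $-1$ if necessary, which changes the sign of $\mu$, we may assume that $1\in P$. Then $2\in P$, since otherwise $1+(-2)\in P$. It follows that $P=\NN$. If $b>0$ and $a\prec b$, then $a$ and $b-a$ lie in $P$ by \eqref{E:sym}, so $0<a<b$. The same argument applies to the negative integers. Thus
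$$1\prec2\prec3\prec\cdots\prec-3\prec-2\prec-1.$$

\emph{Step 4. The factors between consecutive zeros.} By Corollary~\ref{nozero}, $Z_{<1}=\mathbf e_{b_0}$ and $Z_{n,n+1}=\mathbf e_{b_n}$ for some $b_0,b_1,\ldots\in\CC$. For $n\geq1$ we get $0=L_n=2(b_0+\cdots+b_{n-1})$. So all these factors are trivial. The same holds on the negative side, because $R_{-n}=0$. Hence, with $Z_N:=Z_{N,-N}$,
\begin{equation}\label{E:middle}
Z=[1]\cdots[N]\cdot Z_N\cdot[-N]\cdots[-1].
\end{equation}
In particular $E_{Z_N}(u)=e^{-\mu u/2}\prod_{n>N}(1-u^2/n^2)$.

\emph{Step 5. The middle factor.} Let $Z$ be of type $(1,C)$. Consider the series $G$ for the index $(1,\fs,1)$, with $J$ its first and last positions. Its double residue at $(N,-N)$ is $Z_N(\fs)$. Since $|E_Z'(\pm N)|=1/N$, Lemma~\ref{mero}(1) with $R=N$ shows that $Z_N$ is of type $(e^{O(N)},15C)$. Also $|1/E_{Z_N}|\leq e^{O(N)}$ on $|u|\leq N/2$.

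We may therefore apply Proposition~\ref{small}(2) with $R=N/2$ to the indices with $w>r$. For the indices $\{1\}^r$ we use the formula for $E_{Z_N}$. For every fixed $\fs$, this gives
$$Z_N(\fs)=\mathbf e_{\mu/2}(\fs)+O\big((\log N)^{\dep(\fs)}/N\big).$$
The values of the two outer products in \eqref{E:middle} are bounded by powers of $\log N$, and \eqref{E:limit} follows.
\end{proof}

\subsection{Main result and an example}

\begin{proof}[Proof of Theorem~\ref{main}]
The listed characters are symmetric solutions of exponential type by Proposition~\ref{exist} and \cite{H20}. Conversely, let $Z$ be a non-trivial one.

Suppose that $K$ is non-archimedean. By \eqref{E:ones}, $|\mu|^r\leq C^r/r!$ for all $r$, so $\mu=0$. Theorem~\ref{finite} with $t=0$ shows that $K$ has characteristic $p$ and that $Z$ is as in (1). The constant $c=Z(2,\{1\}^{p-2})/Z(\{1\}^{p-1})$ lies in the original field.

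Suppose that $K=\CC$. If $\mu=0$, then $E_Z=1$, and $Z$ is trivial by Corollary~\ref{nozero}. So $\mu\neq0$. By Theorem~\ref{infinite}, $Z$ is a scaling of one of the two conjugate limits \eqref{E:limit}. This applies in particular to $\zeta_{RS}$. The two limits are therefore scalings of $\zeta_{RS}$ and $\overline{\zeta_{RS}}$, which proves (2).
\end{proof}

Integrality alone cannot replace \eqref{E:type}.

\begin{example}
Let $\zeta_p$ denote the stuffle-regularized $p$-adic MZVs, and put
$$Z(\fs):=\sum_{i=0}^r(-1)^{s_{i+1}+\cdots+s_r}\zeta_p(s_1,\dots,s_i)\,\zeta_p(s_r,\dots,s_{i+1}).$$
This is a symmetric solution with $\mu=0$ \cite{FJ07,J14}. It is non-trivial, since $Z(1,k-1)=k\zeta_p(k)$ for odd $k\geq3$, and these values are not all zero \cite{F04}. By Theorem~\ref{AHY} and the regularization formulas, $|Z(\fs)|\leq C^{\wt(\fs)}$ for some $C$, so a scaling of $Z$ is integral. By Theorem~\ref{main}, it is not of exponential type.
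\end{example}

\section{$p$-adic MZVs and finite MZVs}
\subsection{Characterization of $p$-adic MZVs}
Let $\Phi\in\CC_p\langle\!\langle e_0,e_1\rangle\!\rangle$ be group-like, with no terms of degree $1$ or $2$. Suppose that its coefficients
$$\zeta_\Phi(\fs):=\langle\Phi,e_1e_0^{s_1-1}\cdots e_1e_0^{s_r-1}\rangle$$
satisfy the regularized double shuffle relations. The \emph{depth} of a word is its number of letters $e_1$. We call $\Phi$ a \emph{convergent solution} if its coefficients tend to $0$ in each fixed depth. We then put
$$Z_\Phi(\fs):=\sum_{l\geq0}\langle\Phi e_1\Phi^{-1},w_\fs e_0^l\rangle.$$

We use the following result of Jarossay \cite{J18}, whose case $a=1$ was conjectured in \cite{AHY}. For $a\in\NN$, the $p$-adic MZVs defined by the $a$-th power of Frobenius form a convergent solution $\Phi_{p,a}$, and $Z_{\Phi_{p,a}}=h_{p,a}$. The case $a=1$ gives Deligne's $p$-adic MZVs, normalized so that the depth one values are $p^kL_p(k,\omega^{1-k})$.

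\begin{theorem}\label{padic}
Let $\Phi\neq1$ be a convergent solution such that $Z_\Phi$ is of exponential type. Then $Z_\Phi=h_{p,a}$ for some $a\in\NN\cup\{\infty\}$, and $a$ determines $\Phi$. If $a$ is finite, then $\Phi=\Phi_{p,a}$.

In particular, $\Phi_{p,1}$ is the only convergent solution $\Phi\neq1$ for which $Z_\Phi$ vanishes in all depths $\geq p$.
\end{theorem}

\begin{proof}
We first recall why $Z_\Phi$ is a character satisfying \eqref{E:t} with $t=1$ (cf.~\cite{J14,OSY21}). The Lie series $\Phi e_1\Phi^{-1}$ vanishes on the shuffle product of
$$e_1(1-X_1e_0)^{-1}\cdots e_1(1-X_re_0)^{-1}\quad\mbox{and}\quad e_1(1-Ye_0)^{-1}.$$
For $X_r+Y=1$, this is \eqref{E:t}.

Next, let $\dagger$ be the operation that reverses the alphabet and substitutes $-x_i/(1-x_i)$ for $x_i$. It preserves convergent characters, and the antipode formula for $\Phi^{-1}$ gives $Z_\Phi=\zeta_\Phi\cdot\zeta_\Phi^\dagger$. The regularized stuffle relation says that $\zeta_\Phi\cdot\eta$ is a character, where $\eta$ is supported on the indices $\{1\}^r$ and
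$$\sum_r\eta(\{1\}^r)u^r=\exp\sum_{k\geq2}\frac{(-1)^{k-1}}k\zeta_\Phi(k)u^k.$$
As $\zeta_\Phi(2)=0$, all $\zeta_\Phi(2k)$ vanish, so $\eta\cdot\eta^\dagger$ is trivial. Hence $Z_\Phi=(\zeta_\Phi\cdot\eta)\cdot(\zeta_\Phi\cdot\eta)^\dagger$ is a character.

By Theorem~\ref{finite}, it remains to show that $Z_\Phi$ determines $\Phi$. Suppose that $Z_\Phi=Z_{\Phi'}$, and that $\Phi$ and $\Phi'$ first differ in depth $d$. Put
$$g(X_0,\dots,X_d):=\sum\langle\Phi'-\Phi,e_0^{l_0}e_1\cdots e_1e_0^{l_d}\rangle X_0^{l_0}\cdots X_d^{l_d}.$$
This series converges on the unit polydisc and has no constant term. Its homogeneous parts solve the linearized double shuffle equations, and are even if $d=1$. Hence $g$ is invariant under simultaneous translation and under cyclic permutation of its variables \cite{Gon01,Br21}.

In depth $d$, the equality $Z_\Phi=Z_{\Phi'}$ reads
$$g(0,X_1,\dots,X_d)=g(X_1,\dots,X_d,1).$$
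By the two invariances, $g$ has period $1$ in each variable. A non-zero power series converging on the closed unit disc has finitely many zeros there. So $g$ is constant, and hence zero, a contradiction.

For the last assertion, note that a bounded function supported in depth less than $p$ is of exponential type. Moreover $h_{p,a}$ does not vanish on all $\{1\}^r$ with $r\geq p$ when $a\geq2$, because $E_{h_{p,a}}$ then has at least $p$ zeros.
\end{proof}

\subsection{Relations among finite MZVs}
Let $\mathcal F$ be the quotient of $\cQ$ by the ideal generated by the relations \eqref{E:t} with $t=0$. Let $\mathcal D_m\subset\mathcal F$ be the ideal spanned by the indices of depth greater than $m$.

\begin{corollary}\label{null}
Let $\xi\in\mathcal F$ be homogeneous of positive weight.
\begin{enumerate}
\item We have $\zeta_{<p}(\xi)\equiv0\pmod p$ for all primes $p\leq m+1$ if and only if $\xi$ is nilpotent modulo $\mathcal D_m$.
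\item We have $\zeta_{\mathcal A}(\xi)=0$ if and only if there is $D\in\NN$ such that $D\xi$ is nilpotent modulo $\mathcal D_m$ for every $m$.
\end{enumerate}
\end{corollary}

\begin{proof}
An element of $\mathcal F/\mathcal D_m$ is nilpotent if and only if every homomorphism to a field kills it. Give such a field the trivial absolute value. The homomorphism is then a symmetric solution of exponential type. By Theorem~\ref{main}, it is trivial or a scaling of $\zeta_{<p}\bmod p$. The latter kills $\mathcal D_m$ exactly when $p\leq m+1$. This proves (1), and (2) follows by applying (1) to $D\xi$.
\end{proof}

Section~3 holds in every characteristic, and Carlitz multiple polylogarithms at $(1,\dots,1)$ obey the stuffle product. So we end by returning to the setting of \cite{Che20}.

\begin{question}
Is there a system of relations over $\mathbb F_q[\theta]$ whose solutions, under one local bound, correspond to the places of $\mathbb F_q(\theta)$ and determine the adelic MZVs?
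\end{question}

\end{document}
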